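\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\KK}{\mathbb{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Dimension bounds for the uniform Tits alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 20F69; Secondary 20G15, 11G50}
\keywords{Linear groups, free subgroups, growth, heights.}

\begin{abstract}
We bound the word length of a free pair in a non virtually solvable subgroup
of $GL_d(K)$ in terms of $d$. In positive characteristic the bound is
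polynomial, and no sublinear bound holds. In characteristic zero it is
$\exp(d^{1/2+o(1)})$ in general and polynomial for neat groups. Corresponding
estimates hold for the Cheeger constant, the growth rate and the height gap.
\end{abstract}

\maketitle

The results are stated in the first two sections and proved in the third.
The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants.

\section{Short free pairs in linear groups}

Fix a field $K$, an integer $d\geq2$ and a finite symmetric set
$\Sigma\subset GL_d(K)$ containing the identity $e$. We assume that the group
$\Gamma=\langle\Sigma\rangle$ is not virtually solvable. The following notion
comes from \cite{BG1}.

\begin{definition}
The \textbf{independence diameter} $d_\Gamma(\Sigma)$ is the least $n$ for
which two elements of $\Sigma^n$ generate a free group of rank two. Its
supremum over all such generating sets of $\Gamma$ is denoted $d_\Gamma$.
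\end{definition}

Tits \cite{Tits} showed that $d_\Gamma(\Sigma)$ is finite, and Breuillard and
Gelander \cite{BG1,BG2}, extending work of Eskin, Mozes and Oh \cite{EMO},
showed that $d_\Gamma$ is finite. By Breuillard's strong Tits alternative
\cite{Br1}, $d_\Gamma$ is bounded by a function of $d$ alone. That theorem
does not specify the function, and to our knowledge not even an exponential
bound has been given, in any characteristic. Our purpose is to estimate it.

\begin{definition}
Let $K$ have characteristic zero, and let $\mathfrak s$ be the Lie algebra of
the Zariski closure of $\Gamma$ modulo its radical. An element of $\Gamma$ is
\textbf{active} if its action on $\mathfrak s$ has an eigenvalue which is not
a root of unity, or is unipotent and non-trivial.
\end{definition}

\begin{theorem}\label{main}(Quantitative Tits alternative)
\begin{enumerate}
\item If $K$ has positive characteristic, then $d_\Gamma\leq d^{C}$.
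\item If $K$ has characteristic zero, then
$d_\Gamma\leq\exp(C\sqrt d\,\log^7d)$.
\item If $K$ has characteristic zero and $\Sigma^n$ contains an active
element, then $d_\Gamma(\Sigma)\leq d^{C}n$.
\end{enumerate}
\end{theorem}

Recall that $\Gamma$ is \textit{neat} if the eigenvalues of each of its
elements generate a torsion free group. In a neat group every element acting
non-trivially on $\mathfrak s$ is active, because its eigenvalues on
$\mathfrak s$ are ratios of its eigenvalues on $K^d$. Hence
$d_\Gamma\leq d^C$ for neat $\Gamma$. The polynomial bounds cannot be
improved beyond the value of the exponent, as far as (1) is concerned:

\begin{proposition}\label{lower}
In every characteristic there are examples with
$d_\Gamma(\Sigma)\geq\lfloor d/4\rfloor/16$.
\end{proposition}

Let $\kappa_\Gamma$ and $h_\Gamma$ be the uniform $\ell^2$-Kazhdan constant
and the uniform Cheeger constant of \cite{BG1}. The inequalities
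$\sqrt{8h_\Gamma}\geq\sqrt2\,\kappa_\Gamma\geq\kappa_{F_2}/d_\Gamma$ recorded
there give:

\begin{corollary}
Both $\kappa_\Gamma$ and $h_\Gamma$ are at least
$\exp(-C\sqrt d\,\log^7d)$. They are at least $d^{-C}$ if $K$ has positive
characteristic or $\Gamma$ is neat.
\end{corollary}

\section{The height gap and the growth rate}

Write $h$ for the absolute logarithmic Weil height. For
$\Sigma\subset GL_d(\Qb)$, Breuillard \cite{Br2} defined a normalized height
$\widehat h(\Sigma)$, the weighted sum over all places of $\log^+$ of the
joint spectral radius of $\Sigma$. An eigenvalue $\alpha$ of an element of
$\Sigma^n$ satisfies $h(\alpha)\leq n\widehat h(\Sigma)$. His height gap
theorem says that $\widehat h(\Sigma)\geq\varepsilon_d>0$.

Chen, Hurtado and Lee \cite{CHL} gave a second proof, using almost laws whose
length they bound by a double exponential in $d$. They note that
$\varepsilon_d=O(1/d)$ and record Breuillard's question whether
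$\varepsilon_d$ has a polynomial lower bound. We obtain the following, by an
argument which uses neither proof.

\begin{theorem}\label{gap}(Quantitative height gap)
If $\Sigma\subset GL_d(\Qb)$, then some element of $\Sigma^n$ has an
eigenvalue of height at least $1$, where $n\leq\exp(C\sqrt d\,\log^7d)$. If
$\Sigma$ contains an active element one can take $n\leq d^C$. In either case
$\widehat h(\Sigma)\geq1/n$.
\end{theorem}

Counting the words in a free pair, we also get from Theorem \ref{main}:

\begin{corollary}
The growth rate $\lim\frac1n\log\#\Sigma^n$ is at least
$\exp(-C\sqrt d\,\log^7d)$. It is at least $d^{-C}$ if $K$ has positive
characteristic or $\Gamma$ is neat.
\end{corollary}

Sauer and Schesler \cite{SS} showed that for $d$ a large power of $2$ the
group $SL_d(\mathbb F_p[t])$ has generating sets with growth rate at most
$d^{-0.23}$. So in positive characteristic the least growth rate in dimension
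$d$ lies between two negative powers of $d$.

\section{Proofs}

\subsection{Reduction to simple groups}

From now on $G\leq SL(V)$ is the image of a simply connected simple algebraic
group under an irreducible representation with fundamental highest weight,
and $m=\dim V$. Thus $\dim G<m^2$, and $|\langle\chi,\alpha^\vee\rangle|\leq6$
for all weights $\chi$ of $V$ and all coroots $\alpha^\vee$. A subset of $G$
is \textit{dense} if it is finite, symmetric, contains $e$ and generates a
Zariski dense subgroup.

Let $\KK$ be a number field, or the function field of a curve over an
algebraically closed field. We pass to finite extensions without mention. The
usual weighted sum over the places $v$ is written $\int$, and its Archimedean
and non-Archimedean parts are $\int_\infty$ and $\int_f$. So
$\int\log|\alpha|_v=0$ and $h(\alpha)=\int\log^+|\alpha|_v$ for
$\alpha\neq0$. Put $\varepsilon_v=1$ for Archimedean $v$ and
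$\varepsilon_v=0$ otherwise. Then $\varepsilon=\int\varepsilon_v$ is $1$ for
number fields and $0$ for function fields. Let $\mathbb C_v$ be the completed
algebraic closure of $\KK_v$. We will prove:

\begin{proposition}\label{A}
If $\Sigma\subset G(\Qb)$ is dense, some element of $\Sigma^n$ has an
eigenvalue of height at least $1$, where $n\leq\exp(O(\sqrt m\log^7m))$. One
can take $n\leq m^{O(1)}$ if some element of $\Sigma$ has an eigenvalue which
is not a root of unity, or is non-scalar with a single eigenvalue.
\end{proposition}

\begin{proposition}\label{B}
Let $\Sigma\subset G(\KK)$ be dense. If some element of $\Sigma$ has an
eigenvalue whose height is positive and at least $\varepsilon$, then
$d_{\langle\Sigma\rangle}(\Sigma)\leq m^{O(1)}$.
\end{proposition}

If $\langle\Sigma\rangle$ acts linearly on a space of dimension $D$, then
$\Sigma^Du$ and $\langle\Sigma\rangle u$ have the same span, since the spans
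of $\Sigma^ju$ increase until they are invariant. We call this \textit{linear
escape}. With Burnside's theorem it provides, for dense $\Sigma$, a basis
$e_1,\dots,e_{m^2}\in\Sigma^{m^2}$ of $\End V$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{gap}]
We may take $K$ algebraically closed, and $n=1$ in Theorem \ref{main}(3).
Let $H$ be the Zariski closure of $\Gamma$. The adjoint semisimple quotient
of $H^\circ$ has at most $d$ simple factors, each of rank at most $d$. Choose
one, $G_1$. The elements of $\Gamma$ which preserve $G_1$ and act on it by
inner automorphisms form a subgroup $\Gamma_1$ of index at most $6d$. It is
generated by $\Sigma^{12d}\cap\Gamma_1$ and has Zariski dense image in $G_1$.

Lift these generators to the simply connected cover and apply a fundamental
representation of dimension $m\leq\max(2d+1,248)$. This gives a dense set
$\Sigma_1\subset G$. The kernels involved are finite, so a free pair of words
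in $\Sigma_1$ yields a free pair in $\Gamma$.

Suppose that an element of $\Sigma_1^{3m^2}$ has a trace $t$ which is
transcendental over the prime field. Complete $t$ to a transcendence basis of
the field generated by the matrix entries, and let $k$ be the algebraic
closure of the field generated by the other basis elements. The entries lie
in a function field of one variable over $k$, in which $h(t)>0$. So
Proposition \ref{B} applies to $\Sigma_1^{3m^2}$.

Otherwise, as the trace form is non-degenerate, left multiplication by each
generator has an algebraic matrix in the basis $(e_i)$. In positive
characteristic $\langle\Sigma_1\rangle$ would then be finite, which it is
not. In characteristic zero $\sum\Qb e_i$ is a $\Qb$-form of the algebra
$\End V$ containing $\Sigma_1$. We may therefore conjugate $\Sigma_1$ into
$SL_m(\Qb)$ and apply Proposition \ref{A}, followed by Proposition \ref{B}.

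If $s\in\Sigma$ is active, then for a suitable $G_1$ and some $j\leq d$ the
element $s^{6j}$ lies in $\Gamma_1$ and has active image in $G_1$. The second
part of Proposition \ref{A} then applies. This proves Theorem \ref{main}.

For Theorem \ref{gap}, note that two weights of $V$ differ by a sum of at
most $m$ roots, and that the weights add up to zero. So if $g\in\Gamma_1$
gives an eigenvalue of height at least $1$ on $V$, some root takes on it a
value of height at least $1/m$. This value is a ratio of two eigenvalues of
$g$ on $\Qb^d$. Hence $g^{2m}$ has an eigenvalue of height at least $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $a,b\in GL_2(K)$ be a free pair and $n=\lfloor d/2\rfloor$. In
$\langle a,b\rangle\wr\mathbb Z/n\leq GL_d(K)$ take as generators the shift,
$a$ placed at $0$, and $b$ placed at $\lfloor n/2\rfloor$. A word of length
less than $\lfloor n/2\rfloor$ never places $a$ and $b$ in the same
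coordinate, so it is trivial whenever it is trivial in the metabelian group
$\mathbb Z^2\wr\mathbb Z$. Apply this to $[[x,y],[x,y^{-1}]]$, a word of
length at most $16$ in $x,y$.
\end{proof}

\subsection{Almost invariant norms}

We begin the proof of Proposition \ref{A}. We may assume
$\#\Sigma\leq m^{O(1)}$, while keeping any given element. Indeed, at most
$m^4$ elements of $\Sigma$ suffice to generate the same algebra as $G$ in the
conjugation action on $\End V$. A subgroup of $G$ containing them has the same
invariant subspaces there as $G$. Considering the Lie algebra of its closure,
we see that it is finite or Zariski dense. If it is finite, an abelian normal
subgroup spans a $G$-stable commutative semisimple algebra. This consists of
scalars, since $G$ is connected and irreducible. By the Jordan--Schur theorem
\cite[\S36]{CR} the group has order at most $m(\sqrt{8m}+1)^{2m^2}$. So adding
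$O(m^3)$ further generators makes it infinite.

The next lemma is an averaged form of the diffusive growth of displacement
used in \cite{Br2}. Norms are Euclidean or Hermitian at Archimedean places
and ultrametric elsewhere, and are extended to $V\otimes\mathbb C_v$.

\begin{lemma}\label{norms}
Let $0<\delta<1$. There is $n\leq m^{O(1)}\delta^{-2}$ with the following
property. If all eigenvalues of elements of $\Sigma^n$ have height less than
$1$, there are norms on the spaces $V\otimes\KK_v$, almost all standard, such
that $\delta_v=\max_{s\in\Sigma}\log\|s\|_v$ satisfies
$\int\delta_v\leq\delta$.
\end{lemma}

\begin{proof}
The norms on $V\otimes\KK_v$ form a proper CAT(0) space, a symmetric space or
an extended building. The distance between two norms is the Euclidean length
of the vector of logarithms of their ratios on a common orthogonal basis. Let
$s$ be uniform in $\Sigma$ and put $\Phi(x,y)=\mathbb E\dist(x,sy)^2$. As the
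$e_i$ span $\End V$, the function $\Phi(x,x)$ is proper modulo scalars. We
take as our norm a minimizer $x$, choosing the standard norm when it is
invariant.

Since $\Phi$ is symmetric and jointly convex, $x$ also minimizes
$\Phi(\cdot,x)$. In other words $x$ is the barycenter of the points $sx$. The
variance and Jensen inequalities \cite[4.4, 6.2]{St} give, for every $o$,
\[
\mathbb E\dist(o,sx)^2\geq\dist(o,x)^2+\Phi(x,x),\qquad
\mathbb E\dist(o,sx)\geq\dist(o,x).
\]
Let $l=\max_s\dist(x,sx)$, so that $l\geq\delta_v$ and
$\Phi(x,x)\geq l^2/\#\Sigma$. For the random walk $\gamma_j$ put
$D_j=\dist(x,\gamma_jx)$. Both $D_j$ and $D_j^2-j\Phi(x,x)$ are
submartingales. Let $B$ be a positive integer, $n_0=8B^2\#\Sigma$, and stop
when $D_j\geq Bl$. The stopped process is at most $2Bl$, so the second
submartingale shows that we stop by time $n_0$ with probability at least
$1/2$. The first gives $\mathbb ED_{n_0}\geq B\delta_v/2$.

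Take $n=n_0+2m^2$. By Cramer's rule for the trace form, the coordinates of
$g\in\Sigma^{n_0}$ in the basis $(e_i)$ have height $m^{O(1)}$. Hence
$\int\log\|g\|_v\leq m^{O(1)}(1+\int\delta_v)$. Also
$\dist(x,gx)\leq m^2\log\|g\|_v$, because $\det g=1$. Therefore
$B\int\delta_v\leq m^{O(1)}(1+\int\delta_v)$, and $B=m^{O(1)}/\delta$
suffices.
\end{proof}

\subsection{Short vectors and the spectra of short words}

Fix such norms, an integer $\ell\geq m^2$ and an element $g\in\Sigma^\ell$.
Put $\rho_v=\ell\delta_v$ and $\rho=\int\rho_v$. Throughout this subsection
we assume $\rho\leq m^{-C}$ with $C$ large. We will restrict the spectrum of
$g$, in the spirit of Blichfeldt's theorems on finite primitive groups. The
method is to apply a function of $g$ to a nearly shortest vector and get a
shorter one.

For $0\neq u\in V(\Qb)$ put $h(u)=\int\log\|u\|_v$. This is bounded below,
since it differs boundedly from the usual projective height. Call $u$
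\textit{short} if $h(u)\leq\inf h+\frac1{100}$.

\begin{lemma}\label{short}
If $y_1,\dots,y_t\in\End V$ are non-zero and $m^t\leq\ell$, there is a short
$u$ with $y_iu\neq0$ for all $i$.
\end{lemma}

\begin{proof}
Take $u_0$ with $h(u_0)\leq\inf h+\frac1{200}$. The map
$x\mapsto\bigotimes_iy_ixu_0$ is non-zero on $G$, since $G$ is connected and
irreducible. By linear escape in $V^{\otimes t}$ it is non-zero at some
$x\in\Sigma^\ell$. Take $u=xu_0$.
\end{proof}

The following is a form of the classical discriminant estimate for numbers of
small height.

\begin{lemma}\label{unit}
If $N\geq2$ and $\beta\in\Qb^*$ is not a root of unity of order at most $N$,
then
\[
\int\log^+\frac1{N^{\varepsilon_v}|1-\beta|_v}\leq\frac{\log N}{N-1}+Nh(\beta).
\]
\end{lemma}

\begin{proof}
Let $\Delta=\prod_{0\leq i<j<N}(\beta^j-\beta^i)\neq0$ and $M=\binom N2$. The
quantity $|\Delta|_v^{1/M}\max(1,|\beta|_v)^{-N}$ is at most
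$N^{\varepsilon_v/(N-1)}$, by Hadamard's inequality for the Vandermonde
determinant. It is also at most $N^{\varepsilon_v}|1-\beta|_v$, factor by
factor. Use the smaller bound at each place in the product formula.
\end{proof}

Let $N$ be a large fixed power of $m$, chosen before the exponent in
$\rho\leq m^{-C}$. Call two eigenvalues of $g$ \textit{distant} if their ratio
is not a root of unity of order at most $N$. Let $\kappa_v$ be the sum of the
integrands of Lemma \ref{unit} over the ratios of distant eigenvalues. The
eigenvalues have modulus between $e^{-\rho_v}$ and $e^{\rho_v}$, so
$m\int\kappa_v\leq10^{-3}$. Distant eigenvalues differ by at least
$s_v=N^{-\varepsilon_v}e^{-\rho_v-\kappa_v}$. At Archimedean places this holds
for any two distinct eigenvalues.

Let $P_\alpha$ be the projections onto the generalized eigenspaces of $g$. For
a function $\phi$ on the spectrum put $\phi(g)=\sum\phi(\alpha)P_\alpha$.
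Suppose that $|\phi|_v\leq1$ and that $\phi$ takes equal values at eigenvalues
less than $s_v$ apart. Viewing $\phi$ as locally constant, its divided
differences of order $j$ are at most $(2^{\varepsilon_v}/s_v)^j$. This follows
by induction: for $j\geq1$, either $\phi$ is constant on the nodes and the
difference vanishes, or we can divide by the difference of two nodes at
distance at least $s_v$. At a non-Archimedean place Newton's interpolation
formula now gives
\begin{equation}\label{newton}
\log\|\phi(g)\|_v\leq m(2\rho_v+\kappa_v).
\end{equation}

At an Archimedean place, write $g$ in an orthonormal basis as a diagonal
matrix $g^0$ plus a strictly upper triangular matrix. The Hilbert--Schmidt
norm $\omega_v$ of the latter satisfies
\begin{equation}\label{omega}
\omega_v^2=\|g\|_{HS}^2-\|g^0\|_{HS}^2\leq4m\rho_ve^{2\rho_v}.
\end{equation}
Each entry of $\phi(g)-\phi(g^0)$ is a sum, over increasing chains of indices,
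of a product of off-diagonal entries times a divided difference
\cite[Theorem 4.11]{Hi}. So for every $\phi$,
\begin{equation}\label{normal}
\|\phi(g)-\phi(g^0)\|_v\leq\xi_v\max|\phi|_v,\qquad
\xi_v=\sum_{j=1}^{m-1}(2\omega_v/s_v)^j .
\end{equation}
We have $1+m\xi_v\leq(1+2m\omega_v/s_v)^m$, and hence
\begin{equation}\label{xi}
\int_\infty\log(1+m\xi_v)\leq
m\Big(2\rho+\int\kappa_v+4m^2N\sqrt\rho\Big)\leq\tfrac1{100}.
\end{equation}
If $\phi_1,\phi_2$ are the indicators of two complementary parts of the
spectrum, then $\phi_1(g^0),\phi_2(g^0)$ are complementary orthogonal
projections. By (\ref{normal}) and (\ref{xi}), for every $u\neq0$,
\begin{equation}\label{halves}
\frac12\sum_{i=1,2}\int_\infty\log\frac{\|\phi_i(g)u\|_v}{\|u\|_v}
\leq-\frac{\log2}2+\frac1{100}.
\end{equation}

\begin{lemma}\label{roots}
All eigenvalues of $g$ are roots of unity.
\end{lemma}

\begin{proof}
Otherwise, as $\det g=1$, some ratio of eigenvalues is not a root of unity.
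The spectrum then splits into two non-empty parts such that eigenvalues in
different parts are distant. Take a short $u$ with $\phi_1(g)u$ and
$\phi_2(g)u$ non-zero. By (\ref{newton}) and (\ref{halves}) one of them has
height less than $h(u)-\frac14$, which is impossible.
\end{proof}

Put $\Lambda=\lceil\log m\rceil+1$.

\begin{lemma}\label{jordan}
The element $g$ has finite order if it has a single eigenvalue, or if
$\rho\leq\exp(-C\sqrt m\,\Lambda)$.
\end{lemma}

\begin{proof}
Let $J(\beta)$ be the size of the largest Jordan block at $\beta$, and suppose
that the maximum $J=J(\alpha)$ is at least $2$. Consider the non-zero operator
\[
y=(g-\alpha)^{J-1}P_\alpha=(g-\alpha)^{J-1}\prod_{\beta\neq\alpha}
\Big(\frac{g-\beta}{\alpha-\beta}\Big)^{J(\beta)}.
\]
By Lemma \ref{short}, $\int\log\|y\|_v\geq-\frac1{100}$. At an Archimedean
place $g-\alpha$ has norm at most $\omega_v$ on $P_\alpha V$, so
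$\|y\|_v\leq\omega_v^{J-1}(1+\xi_v)$.

The quantity $-\int_f\log|\alpha-\beta|_v$ equals $\log p/\varphi(q)$ if the
order $q$ of $\beta/\alpha$ is a power of a prime $p$, and is zero otherwise.
For each $q$ there are at most $\varphi(q)$ such $\beta$, and
$\sum J(\beta)\leq m$. Treating $q\leq\sqrt m$ and $q>\sqrt m$ separately, the
denominators contribute at most $3J\sqrt m\,\Lambda$ to $\int_f\log\|y\|_v$.
By (\ref{omega}) and the concavity of the logarithm,
\[
\int\log\|y\|_v\leq(J-1)\big(\log(2\sqrt{m\rho})+\rho\big)+1+3J\sqrt m\,\Lambda,
\]
and the last term is absent if there is a single eigenvalue. In both cases the
right side is less than $-1$, a contradiction.
\end{proof}

Put $k=2000\Lambda^2$ and $D=\lceil2\sqrt{m\Lambda}\rceil$. By Chebyshev's
estimates we can choose a set $\mathcal Q$ of $k$ primes not dividing $m$,
each of size $O(\sqrt m\,\Lambda^{7/2})$, with
\begin{equation}\label{primes}
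\sum_{p\in\mathcal Q}\frac{D\log p}{p-1}\leq\frac1{100}.
\end{equation}
We will use the absolute Siegel lemma that follows from Zhang's theorem on
successive minima (\cite[Theorem 5.2]{Zh}, see \cite{GR}). Let $E$ be a space
of dimension $n$ over a number field, with Hermitian norms at the Archimedean
places and the norms defined by a lattice at the others. Let $h(E)$ be the
height of the wedge product of a basis. Then $E\otimes\Qb$ contains a non-zero
vector of height at most $h(E)/n+\frac12\log n$.

\begin{lemma}\label{order}
Assume $\ell\geq m^{2k}$. If $g$ has finite order, this order is prime to some
$p\in\mathcal Q$.
\end{lemma}

\begin{proof}
Otherwise some power $g_0$ of $g$ has order $q=\prod_{p\in\mathcal Q}p$. Its
eigenvalues lie in $\mu_q=\prod\mu_p$, whose coordinates we denote by $X_p$.
No $X_p$ is constant on the spectrum, since $\det g_0=1$ and $p\nmid m$. By
Lemma \ref{short} there is a short $u$ such that no $X_p$ is constant on the
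set $S\subset\mu_q$ of eigenvalues of $g_0$ occurring in $u$. Functions of
$g_0$ are functions of $g$, so (\ref{normal}) and (\ref{halves}) apply to
them.

A \textit{line} of direction $p$ is a maximal subset of $S$ on which all
coordinates other than $X_p$ are constant. It is \textit{rich} if it has at
least $D$ points. Two lines share at most one point, so $t\leq D$ rich lines
cover at least $tD/2$ points. Hence there are at most $2m/D$ rich lines. A
\textit{junction} is a point on two or more rich lines. For a rich line $L$,
let $j(L)$ be one more than the number of junctions on $L$. It is at most the
number of rich lines. Put $W=\sum_L1/j(L)$, summed over the rich lines.

\smallskip\textit{The non-Archimedean places.}
Let $\phi:S\to\Qb$ satisfy $|\phi|_v\leq c_v$. Suppose that on each rich line,
of direction $p$ say, $\phi$ is a polynomial in $X_p$ with coefficients
bounded by $c_v$. We claim that
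\begin{equation}\label{finite}
\int_f\log\frac{\|\phi(g_0)u\|_v}{\|u\|_v}\leq\int_f\log c_v+\frac2{100}.
\end{equation}
If $v\nmid q$, Lagrange interpolation represents $\phi$ by a polynomial with
coefficients bounded by $c_v$. If $v\mid p$ with $p\in\mathcal Q$, the
indicators of the lines of direction $p$ are $v$-integral polynomials. On such
a line which is not rich, interpolation loses at most a factor $p^{D/(p-1)}$.
So $\phi(g_0)u$ is obtained by applying to $u$ a polynomial in $g$ with
coefficients bounded by $c_v$, respectively $c_vp^{D/(p-1)}$. We reduce it
modulo the characteristic polynomial of $g$, which is integral, and use
$\|g^i\|_v\leq e^{m\rho_v}$ for $i<m$. Now (\ref{primes}) gives the claim.

Every direction $p$ has a rich line. For otherwise we could split $S$ in two
according to the value of $X_p$, and (\ref{halves}) and (\ref{finite}) would
contradict the shortness of $u$. In particular $D\leq m$ and $W\geq1$.

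\smallskip\textit{An upper bound for $W$.}
Let $L$ be rich of direction $p$. Put $j=j(L)$ and $n=2\Lambda j$, so that
$n\leq4\Lambda m/D\leq D$. Let $L'$ be $L$ without its junctions. Let $E$ be
the space of polynomials $F$ of degree less than $n$ such that $F(X_p)$
vanishes at the junctions of $L$. Its dimension is $n'=n-j+1\geq n/2$. It is
defined by $j-1$ equations whose coefficients are roots of unity. By duality
and Hadamard's inequality, its height for the standard norms is at most
$\frac j2\log n\leq n'/2$.

For $F\in E$ let $\phi_F$ equal $F(X_p)$ on $L'$ and $0$ elsewhere. At an
Archimedean place, decompose $u$ along the orthogonal eigenspaces of $g^0$.
Let $a_{L,v}\|u\|_v$ be the norm of the part lying over $L'$. The sets $L'$
are disjoint, so $\sum_La_{L,v}^2\leq1$. By (\ref{normal}) there is a
probability measure $\nu_v$ on the unit circle such that
\[
\|\phi_F(g_0)u\|_v\leq|F|_v\,t_{L,v}\|u\|_v,
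\]
where
\[
|F|_v^2=\|F\|_{\ell^2}^2+\|F\|_{L^2(\nu_v)}^2,\qquad
t_{L,v}=a_{L,v}+\sqrt m\,\xi_v .
\]
Note that $\sum_Lt_{L,v}^2\leq(1+m\xi_v)^2$. At the other places let $|F|_v$
be the largest absolute value of a coefficient.

The form $\|F\|^2_{L^2(\nu_v)}$ has trace at most $n$ on $E$. So passing to
the norms $|\cdot|_v$ multiplies the Gram determinant by at most
$(1+n/n')^{n'}\leq3^{n'}$. The absolute Siegel lemma gives $F\neq0$ with
\[
\int\log|F|_v\leq\tfrac12(1+\log3+\log n)\leq\tfrac12\log(17\Lambda j).
\]
Since $\deg F<D$, we have $\phi_F(g_0)u\neq0$. As $u$ is short, (\ref{finite})
yields
\[
-\tfrac3{100}\leq\tfrac12\log(17\Lambda j(L))+\int_\infty\log t_{L,v}.
\]
Average this with the weights $q_L=1/(j(L)W)$. By concavity,
\[
\sum_Lq_L\log t_{L,v}\leq\tfrac12\sum_Lq_L\log q_L+\log(1+m\xi_v).
\]
With (\ref{xi}) we obtain $-\frac4{100}\leq\frac12\log(17\Lambda/W)$. Hence
$W\leq19\Lambda$.

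\smallskip\textit{A lower bound for $W$.}
Fix $p\in\mathcal Q$. Let $z\geq1$ be the number of rich lines of direction
$p$, and let $L$ be one of them with $j(L)$ maximal. Through each junction of
$L$ choose another rich line. These lie in distinct slices $\{X_p=c\}$. At
most $2zW$ of them have $j\leq2z$.

Consider a slice containing a rich line with $j>2z$, and let $M$ be a rich
line in it with $j(M)$ maximal. Every rich line meeting $M$ lies in the slice
or has direction $p$. So the slice contains at least $j(M)-z\geq j(M)/2$ rich
lines, and contributes at least $1/2$ to $W$. There are therefore at most $2W$
such slices, and
\[
j(L)\leq1+2zW+2W\leq5zW.
\]
Thus direction $p$ contributes at least $z/j(L)\geq1/(5W)$ to $W$. Summing
over $p$ gives $k\leq5W^2\leq1805\Lambda^2$, contrary to the choice of $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{A}]
Suppose the conclusion fails, so that Lemma \ref{norms} applies. For the
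second assertion take $\ell=m^2$ and $\delta=m^{-O(1)}$. Lemmas \ref{roots}
and \ref{jordan} then contradict the hypothesis.

For the first assertion take
\[
\ell=\prod_{p\in\mathcal Q}(m^{2p}+m^2)\leq\exp(O(\sqrt m\,\Lambda^7)),\qquad
\delta=\ell^{-1}\exp(-C\sqrt m\,\Lambda).
\]
Let $\sigma_p$ be an automorphism of $\Qb$ which raises the roots of unity of
order prime to $p$ to the power $p$. By Lemmas \ref{jordan} and \ref{order},
\[
\prod_{p\in\mathcal Q}\big(\tr(g^p)-\sigma_p(\tr g)\big)=0
\]
for all $g\in\Sigma^\ell$. As $\tr(g^p)$ is linear in $g^{\otimes p}$, the
left side is a matrix coefficient of a representation of dimension $\ell$. By
linear escape it vanishes on $\langle\Sigma\rangle$.

One factor must then vanish on the identity component of the Zariski closure
of the image of $g\mapsto(g,(\sigma_pg)_p)$. So $\tr(g^p)=\tr(\sigma_pg)$ on a
subgroup of finite index, which is still Zariski dense in $G$. Let $\chi$ be
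the highest weight of $V$. The virtual character $\tr(g^p)$ of $G$ contains,
with coefficient $1$, the irreducible character of highest weight $p\chi$,
whose degree exceeds $m$. Since $\tr(\sigma_pg)$ is a character of degree $m$,
this contradicts the linear independence of irreducible characters.
\end{proof}

\subsection{Growth and escape from hypersurfaces}

Let $\Sigma$ now be as in Proposition \ref{B}. Let $\eta$ be the largest
height of an eigenvalue of an element of $\Sigma^{3m^2}$, attained at
$a\in\Sigma^{3m^2}$. Then $\eta>0$ and $\eta\geq\varepsilon$.

We choose new norms. Give $\End V$ the standard norms in the basis $(e_i)$,
and restrict them to a minimal left ideal, identified with $V$. Call a scalar
or an operator $z$ \textit{tame} if $\int\log^+\|z\|_v\leq m^{O(1)}\eta$. Sums
and products of $m^{O(1)}$ tame objects are tame. So are traces and
eigenvalues of tame operators, inverses of non-zero tame scalars, and
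determinants of size $m^{O(1)}$ with tame entries. By Cramer's rule, a
solvable linear system of size $m^{O(1)}$ with tame coefficients has a tame
solution. Applying this to the trace form shows that each element of $\Sigma$
is tame. The spectral projections of a tame operator are tame, by Hermite
interpolation. We nest these rules only a bounded number of times, so the
exponents remain absolute.

As in \cite{Br1}, we select a place by averaging. Let $\alpha$ be an
eigenvalue of some $g\in G$ with $h(\alpha)\geq\eta$. Suppose that
$\Theta_v\geq\varepsilon_v+\log^+|\alpha|_v$ and
$\int\Theta_v\leq m^{O(1)}\eta$. Then
$\log|\alpha|_v\geq\Theta_v/m^{O(1)}>0$ for some $v$. Since $\det g=1$, two
consecutive moduli of eigenvalues of $g$ have ratio $e^\gamma$, where
\begin{equation}\label{gamma}
\gamma\geq\Theta_v/m^{O(1)}.
\end{equation}
We may assume $\Theta_v\geq1$, replacing $|\cdot|_v$ by a power of itself if
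it is non-Archimedean. We write $A\lesssim B$ for
$A\leq\exp(m^{O(1)}\Theta_v)B$. We always include in $\Theta_v$ the terms
$\log^+\|z\|_v$ for the $m^{O(1)}$ tame objects named before $v$ is chosen,
and for the inverses of the non-zero scalars among them. The \textit{unit
points} of a torus over $\mathbb C_v$ are those at which all characters have
modulus one.

\begin{lemma}\label{tori}
For a non-trivial torus $T_0\leq G$ there are
$x_1,\dots,x_r\in\Sigma^{m^2}$, with $r\leq m^2$, such that
$\psi(t)=\prod x_it_ix_i^{-1}$ is a dominant map $T_0^r\to G$.
\end{lemma}

\begin{proof}
The closed connected groups generated by the $\Sigma^j$-conjugates of $T_0$
increase until they are normal, so they equal $G$ for $j=m^2$. Hence a partial
product which is not dense gains dimension on multiplication by one of these
conjugates.
\end{proof}

The next argument is related to the ping-pong with overlaps of Becker and
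Breuillard \cite{BB}.

\begin{proposition}\label{growth}
There is $l\leq m^{O(1)}$ such that $\#\Sigma^{ln}\geq2^n$ for all $n$.
\end{proposition}

\begin{proof}
Let $P_\beta$ be the spectral projections of $a$. Let $T_0$ be the identity
component of the Zariski closure of the group generated by the semisimple part
of $a$. It is a non-trivial torus whose elements have the form
$\sum t_\beta P_\beta$. Take $\psi$ from Lemma \ref{tori}. Torsion points are
Zariski dense in $T_0^r$, so there are $m^2$ of them, $t^{(j)}$, whose images
span $\End V$. These images are tame. For each $\beta$ write $1$ as a
combination of the operators $e_iP_\beta\psi(t^{(j)})$ with tame coefficients.

By linear escape choose $g_1,\dots,g_s\in\Sigma^{m^4}$, with $s\leq m^4$, such
that the $g_i\otimes g_i$ form a basis of the span of all $g\otimes g$,
$g\in G$. Fix a non-zero $s\times s$ minor of their coordinates. Now choose
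$v$ for the element $a$. Let $\pi$ be the sum of the $P_\beta$ above the gap
(\ref{gamma}), and $\pi'=1-\pi$.

Let $0\neq u\in V\otimes\mathbb C_v$. The expressions for $1$ show that each of
$\|\pi\psi(t)u\|$ and $\|\pi'\psi(t)u\|$ is $\gtrsim\|u\|$ at some unit point
$t$. In fact both are so at a common unit point. If $v$ is non-Archimedean,
both attain their maximum at any unit point with sufficiently general
reduction. If $v$ is Archimedean, the unit points form a connected set on
which $\|\psi(t)u\|\gtrsim\|u\|$. So either the two norms agree somewhere, or
one dominates the other throughout, and the assertion holds in both cases.

By Cramer's rule $\psi(t)\otimes\psi(t)$ is a combination of the
$g_i\otimes g_i$ with coefficients $\lesssim1$. Thus
$\|\pi g_iu\|\,\|\pi'g_iu\|\gtrsim\|u\|^2$ for some $i$. This means that
$g_iu$ lies in
\[
\mathcal D=\{u'\neq0:\ E^{-1}\|\pi'u'\|\leq\|\pi u'\|\leq E\|\pi'u'\|\},
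\]
where $E\lesssim1$ is independent of $u$. Expanding $a^{\pm n}P_\beta$ by the
binomial formula, we see that $a^n$ multiplies the ratio
$\|\pi u'\|/\|\pi'u'\|$ by a factor $\gtrsim e^{n\gamma}n^{-2m}$. So
$a^n\mathcal D\cap\mathcal D=\emptyset$ for all $n\geq n_0$, where
$n_0\leq m^{O(1)}$.

Fix $u$ and a finite set $A\subset G$. For some $i$, the set
$A'=\{g\in A:g_igu\in\mathcal D\}$ has at least $\#A/s$ elements. The sets
$a^{jn_0}g_iA'$ for $0\leq j<2s$ are disjoint. Hence
$\#(\Sigma^lA)\geq2\#A$ with $l\leq m^{O(1)}$.
\end{proof}

We insert this in the escape argument of \cite{EMO}. A bound logarithmic in
the degree is proved in \cite{BB}; what we need is the polynomial dependence
on $m$.

\begin{proposition}\label{escape}
A polynomial of degree at most $D$ on $\End V$ which is non-zero on $G$ is
non-zero on $\Sigma^R$, where $R\leq m^{O(1)}\log(2D)$.
\end{proposition}

\begin{proof}
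The big cell parametrizes a dense subset of $G$ by Laurent polynomials of
degree $O(m^2)$, so $\deg G\leq\exp(m^{O(1)})$. By B\'ezout's inequality, a
subset of $G$ defined by polynomials of degree at most $D$ has at most
$B=D^{m^2}\deg G$ irreducible components. By Proposition \ref{growth},
$\#\Sigma^k>B$ for some $k\leq m^{O(1)}\log(2D)$.

Let $P$ be the polynomial, and let $Z_j$ be the proper closed set of $x\in G$
with $P(\Sigma^jx)=0$. It suffices to show that $\dim Z_{j+k+m^2}<\dim Z_j$
whenever $Z_j\neq\emptyset$. Otherwise $Z_{j+k+m^2}$ has a component $Z$ of
dimension $\dim Z_j$. Let $H\neq G$ be the stabilizer of $Z$ under left
translation. The identity components of the groups
$H_i=\bigcap_{g\in\Sigma^i}gHg^{-1}$ decrease until they are normal, so
$H_{m^2}$ is finite. Consider
\[
Y=\{x\in G:\ xgZ\subset Z_j\text{ for all }g\in\Sigma^{m^2}\}.
\]
For $x\in Y$, each $xgZ$ is one of the finitely many components of $Z_j$. So
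$Y$ is a finite union of cosets of $H_{m^2}$, and is finite. It is defined by
polynomials of degree at most $D$, whence $\#Y\leq B$. But
$Y\supset\Sigma^k$.
\end{proof}

\subsection{Interpolation and ping-pong}

We will play ping-pong in an exterior power of $V$, whose dimension may be
exponential in $m$. The separation estimates will come from an interpolation
inequality on $G$, which is insensitive to this dimension.

\begin{lemma}\label{regular}
There is $b\in\Sigma^{m^{O(1)}}$ which has an eigenvalue of height at least
$\eta$, lies in a maximal torus $T$, and separates the weights of $T$ on $V$.
The simple reflections of the Weyl group of $T$ have tame representatives.
\end{lemma}

\begin{proof}
Call $g\in G$ \textit{separating} if distinct weights take distinct values on
its semisimple part. This says that the eigenvalue $1$ of $g$, acting on
$\End V$ by conjugation, has the least possible multiplicity. So it is the
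non-vanishing of a polynomial of degree at most $m^3$. The unipotent part of a
separating element preserves the weight spaces, hence centralizes a maximal
torus and is trivial.

Given $n$, Proposition \ref{escape} lets us choose successively a basis
$y_1,\dots,y_{m^2}$ of $\End V$ in $\Sigma^R$ with every $a^ny_i$ separating.
Here $R\leq m^{O(1)}$ is independent of $n$. The dual basis for the trace form
is tame, so
\[
n\eta\leq\int\log^+\|a^n\|_v\leq m^{O(1)}\big(\eta+\max_ih(\tr a^ny_i)\big).
\]
For a suitable $n\leq m^{O(1)}$, one of the $a^ny_i$ serves as $b$. The weight
projections $P_\chi$ of $T$ are the spectral projections of $b$, so they are
tame.

Fix opposite maximal unipotent subgroups $U,U^-$ normalized by $T$. List the
weights $\chi_1,\chi_2,\dots$ in a decreasing order compatible with $U$. For a
simple reflection $w$ put $E_j=\sum_{i\leq j}P_{\chi_i}$ and
$E_j'=\sum_{i\leq j}P_{w\chi_i}$. By Proposition \ref{escape} there is a tame
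$x\in G$ for which all the maps $E_j'x:E_jV\to E_j'V$ are invertible. The
unique operators $z_j$ with $z_j=E_jz_jE_j'$ and $z_jxE_j=E_j$ are tame, and
so is
\[
z=\sum_jP_{\chi_j}z_jP_{w\chi_j}.
\]
A general $x\in G$ is a product $u'\dot wu$, with $u'\in wU^-w^{-1}$, $u\in U$
and $\dot w$ representing $w$. For such $x$, triangularity gives
$z=\dot w^{-1}$. The set of representatives of $w$ is closed in $\End V$, so
$z$ is a representative whenever it is defined.
\end{proof}

Apply Lemma \ref{tori} to the identity component of the closure of
$\langle b\rangle$. It shows that
$\Sigma_0=\{e\}\cup\{x_ib^{\pm1}x_i^{-1}\}$ is dense. This set also satisfies
the hypothesis of Proposition \ref{B}.

Let $\mathcal P_D$ be the space of functions on $G$ given by polynomials of
degree at most $D$. Since $\dim\mathcal P_D\leq(D+1)^{m^2}$, there is
$D\leq m^{O(1)}$ such that $N=\dim\mathcal P_{D+m^2}$ and
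$N'=\dim\mathcal P_D$ satisfy $N'\geq\frac{199}{200}N$. Choose bases of these
two spaces consisting of monomials in the functions $\tr(ge_i)$. By
Proposition \ref{escape} there are sets $X,X'\subset\Sigma_0^R$, with
$R\leq m^{O(1)}$, of sizes $N,N'$, on which the evaluation matrices have
non-zero determinants $\Delta,\Delta'$. As $\#\Sigma_0$ and $\log N$ are at
most $m^{O(1)}$, we have $h(\Delta),h(\Delta')\leq Nm^{O(1)}\eta$. We may
therefore include $\frac1N\log^+|\Delta|_v^{-1}$ and
$\frac1N\log^+|\Delta'|_v^{-1}$ in $\Theta_v$.

Now choose $v$ for the element $b$. Call $x\in G(\mathbb C_v)$ \textit{bounded}
if $\|x\|\lesssim1$. The points of $X$ and $X'$ are bounded. Every element of
the Weyl group, being a product of at most $m^2$ simple reflections, has a
bounded representative.

\begin{lemma}\label{remez}
Let $x$ be bounded, and let $P$ be a polynomial over $\mathbb C_v$ of degree
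at most $m^2$. Then $|P(g)|\gtrsim|P(x)|$ for all but at most $N/100$ points
$g\in X$. The implied constant does not depend on $P$.
\end{lemma}

\begin{proof}
Replacing $x$ by a point of $X$ if necessary, we may assume $|P|\leq|P(x)|=1$
on $X$. Parametrize $T$ by the simple coroots, as
$\tau(t)=\sum\chi(t)P_\chi$. The exponents in the monomials $\chi(t)$ are at
most $6$ in absolute value. We have $b=\tau(t)$ for a point whose coordinates
and their inverses are $\lesssim1$. Indeed, a positive multiple of each root is
a difference of weights, and the inverse Cartan matrix has entries $O(m)$.

Let $\Psi(t)$ be the product of $R$ copies of $\prod_ix_i\tau(t_i)x_i^{-1}$ in
independent variables. For $g\in X'$, the Laurent polynomial
$Q_g(t)=P(x\Psi(t)g)$ has degree and number of variables $m^{O(1)}$. Since
$g^{-1}\in\Sigma_0^R$, it takes the value $P(x)$ at a point whose coordinates
and their inverses are $\lesssim1$. So it has a coefficient $\gtrsim1$. If $v$
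is Archimedean, its Mahler measure is then $\gtrsim1$, by Mahler's inequality
\cite[\S1.6]{BoG}. If not, $|Q_g|\gtrsim1$ at unit points with general
reduction. In both cases there is a unit point $t$ such that the bounded
element $z=x\Psi(t)$ satisfies
\[
\Big|\prod_{g\in X'}P(zg)\Big|^{1/N}\gtrsim1 .
\]

Let $(M_j)$ be the chosen basis of $\mathcal P_D$. Translation by $z$ has
determinant $1$ on $\mathcal P_D$, as $G$ has no non-trivial characters. So
the determinant of the functions $PM_j$ on $zX'$ is
$\Delta'\prod_{g\in X'}P(zg)$. On $\mathcal P_{D+m^2}$, the evaluations at the
points of $zX'$ are combinations of those at the points of $X$, with an
$N'\times N$ matrix $A$. The Cauchy--Binet formula gives
\[
\Delta'\prod_{g\in X'}P(zg)=\sum_{Y\subset X,\ \#Y=N'}
\det A_Y\cdot\det(M_j(g))_{g\in Y}\cdot\prod_{g\in Y}P(g).
\]
Up to sign, $\Delta\det A_Y$ is the evaluation determinant obtained from $X$
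by replacing $Y$ with $zX'$. So $|\det A_Y|^{1/N}\lesssim1$, and the same
bound holds for the second determinant. There are at most $2^N$ terms, hence
$|\prod_{g\in Y}P(g)|\geq E^{-N}$ for some $Y$ and some $1<E\lesssim1$. As
$|P|\leq1$ on $Y$, at most $N/200$ of its points have $|P|<E^{-200}$. At most
$N/200$ points of $X$ lie outside $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{B}]
Let $V_+$ be the sum of the weight spaces above the gap (\ref{gamma}), and
$k=\dim V_+$. Let $u_0\in\bigwedge^kV_+$ be a unit vector, of weight $\chi_+$,
and put $\lambda=\chi_+(b)$. This weight has multiplicity one in
$\bigwedge^kV$, and the other weights satisfy
$|\chi(b)|\leq e^{-\gamma}|\lambda|$. All weight projections of $\bigwedge^kV$
have norm $\lesssim1$. Write the one for $\chi_+$ as $u\mapsto f(u)u_0$.

Let $V'$ be the span of $Gu_0$. A Borel subgroup containing $T$ preserves
$V_+$, so the weights of $V'$ lie in the convex hull of the Weyl orbit of
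$\chi_+$. Thus the maximum $\mu$ of $|\chi(b)|^{-1}$ over these weights is
attained at some $w\chi_+$, and $\|b^{-n}|_{V'}\|\lesssim\mu^n$. Since $V_+$ is
not invariant, $V'$ has a second weight, and $|\lambda|\mu\geq e^\gamma$. Let
$\dot w$ be a bounded representative of $w$. All constants below are
independent of $n$.

The polynomials $g\mapsto f(\dot w^{-1}b^{-n}g^{\pm1}u_0)$ have degree at most
$m^2$, and modulus $\mu^n$ at $\dot w^{\pm1}$. By Lemma \ref{remez} there is
$g\in X$ such that both vectors $u_\pm=b^{-n}g^{\pm1}u_0$ satisfy
$|f(\dot w^{-1}u_\pm)|\gtrsim\mu^n$. As in \cite{Tits,BG1} we use the conjugate
$y=b^{-n}gb^n$.

Choose $h_1,h_2,k_1,k_2$ independently and uniformly in $X$, and put
$z_i=h_iyk_i$. Every non-trivial cyclically reduced word in $z_1,z_2$ is
conjugate to a non-empty product of terms $cy^{\pm1}$, where $c$ is one of the
twelve elements
\[
k_ih_j,\quad h_i^{-1}k_j^{-1}\quad(\text{all }i,j),\qquad
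k_ik_j^{-1},\quad h_i^{-1}h_j\quad(i\neq j).
\]
Fix one factor of $c$ and apply Lemma \ref{remez} to the other, at the bounded
point where $c=\dot w^{-1}$. We find that $|f(cu_\pm)|\gtrsim\mu^n$ fails with
probability at most $1/100$. So for some choice all $24$ inequalities hold.

We now have $1\leq E\lesssim1$ with $\|f\|\leq E$, $\|cu_\pm\|\leq E\mu^n$,
$|f(cu_\pm)|\geq\mu^n/E$ and
\[
\|cy^{\pm1}u-\lambda^nf(u)cu_\pm\|\leq Ee^{-n\gamma}(|\lambda|\mu)^n\|u\|
\qquad(u\in V').
\]
By (\ref{gamma}) we can take $n\leq m^{O(1)}$ with $e^{n\gamma}\geq8E^5$. Let
$\mathcal C$ be the cone of non-zero $u\in V'$ with $\|u\|\leq4E^2|f(u)|$. For
$u\in\mathcal C$ and $u'=cy^{\pm1}u$ we get
\[
|f(u')|\geq\frac{(|\lambda|\mu)^n}{2E}|f(u)|>|f(u)|,\qquad
\|u'\|\leq2E(|\lambda|\mu)^n|f(u)|.
\]
So each term $cy^{\pm1}$ maps $\mathcal C$ into itself and increases $|f|$. As
$u_0\in\mathcal C$, no non-empty product of such terms is trivial. Hence
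$z_1,z_2$ are free, and their length in $\Sigma$ is $m^{O(1)}$.
\end{proof}

\begin{remark}
We have not obtained a polynomial bound for all groups in characteristic zero,
so Breuillard's question is not fully answered. By Theorems \ref{main}(3) and
\ref{gap}, it would suffice to find a single active element of length
$d^{O(1)}$. In the remaining case every word of polynomial length acts on
$\mathfrak s$ with roots of unity as eigenvalues. The exponent $\sqrt d$ comes
from the treatment of this case in Lemmas \ref{jordan} and \ref{order}.
\end{remark}

\end{document}
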